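\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.05in]{geometry}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title{Bi-Lipschitz Classification of Random Point Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
At each site of $\Z^d$, $d\ge2$, place an i.i.d.\ number of points which takes every value in $\{a,\dots,b\}$ with positive probability. We show that the resulting metric space has a deterministic bi-Lipschitz type, and that the ratio $b/a\in(1,\infty]$ is a complete invariant. In particular, any two Bernoulli site percolations on $\Z^d$ are almost surely related by a bi-Lipschitz bijection, and Poisson processes in $\R^d$ are almost surely roughly isometric.
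\end{abstract}

\section{Introduction}
Do two independent samples of a random point set have the same geometry? For rough isometries this question goes back to Ab\'ert, Szegedy and Benjamini (see \cite{Peled}), and on the line it was answered by Basu and Sly \cite{BS}. Basu, Sidoravicius and Sly \cite{BSS14} proved that measurable subsets of a square can be expanded by uniformly bi-Lipschitz maps, as a first step towards the same question in the plane.

Here we treat all dimensions $d\ge2$ and a finer relation, the existence of a bi-Lipschitz \emph{bijection}. A bijection has to conserve the number of points at every location and scale. Burago and Kleiner \cite{BK98} and McMullen \cite{McM} showed that this is a real obstruction even for separated nets, all of which are roughly isometric to $\Z^d$. An i.i.d.\ set contains their obstructions in every size, so it is not equivalent to a lattice. We prove that it nevertheless has a deterministic bi-Lipschitz type, and we determine when two such types coincide.

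\subsection{Statement of the Results}
Let $0\le a<b$ be integers. An \emph{occupation law with range $[a,b]$} is a probability measure with support $\{a,a+1,\dots,b\}$. Its \emph{contrast} is $b/a$, which is $\infty$ if $a=0$. Given i.i.d.\ variables $(\xi_z)_{z\in\Z^d}$ with this law, consider the set
\[
\Big\{z+\tfrac{i}{2b}e_1:\ z\in\Z^d,\ 0\le i<\xi_z\Big\}
\]
with the Euclidean metric. Throughout, $d\ge2$, and $X$ and $Y$ are independent sets of this form whose laws have ranges $[a,b]$ and $[a',b']$.

\begin{maintheorem}\label{t:class}
\begin{enumerate}
\item[(i)] If $b/a=b'/a'$, there is a constant $L$, depending only on $d$ and the two laws, such that almost surely there is an $L$-bi-Lipschitz bijection from $X$ onto $Y$.
\item[(ii)] If $b/a\ne b'/a'$, then almost surely there is no bi-Lipschitz bijection from $X$ onto $Y$.
\end{enumerate}
\end{maintheorem}

Thus the probabilities of the individual values play no role. A random net with one or two points per site is equivalent to one with two, three or four points per site, but not to one with one, two or three. The theorem fails for $d=1$, where every separated net is equivalent to $\Z$. The case of infinite contrast gives the following.

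\begin{maintheorem}\label{t:perc}
Let $d\ge2$ and $p,p'\in(0,1)$. The sets of open sites of independent percolations on $\Z^d$ with parameters $p$ and $p'$, with the Euclidean metric, are almost surely bi-Lipschitz equivalent. Two independent homogeneous Poisson processes in $\R^d$ are almost surely roughly isometric.
\end{maintheorem}

For measures $\mu,\nu$ on $\R^d$, write $\mu\approx_D\nu$ if they are the marginals of a measure supported on $\{|x-y|\le D\}$. We derive Theorem \ref{t:class}(i) from a statement about maps of the whole space.

\begin{maintheorem}\label{t:transport}
If $b/a=b'/a'$, there is a constant $L$ such that almost surely some $L$-bi-Lipschitz homeomorphism $\Psi$ of $\R^d$ satisfies $\sum_{x\in X}\delta_{\Psi(x)}\approx_L\sum_{y\in Y}\delta_y$.
\end{maintheorem}

The main deterministic input says that a density can be made almost constant without increasing its contrast.

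\begin{maintheorem}\label{t:equal}
For all $\kappa,\varepsilon\in(0,1)$ there is $L=L(d,\kappa,\varepsilon)$ with the following property. Let $I$ and $I'=cI$ be closed intervals which contain $[1-\kappa,1+\kappa]$ and are contained in $[0,1/\kappa]$. Let $Q$ be a cube and let $\rho:Q\to I$ be measurable with mean $1$. Then there is an $L$-bi-Lipschitz bijection $\psi$ of $Q$, fixing every point of $\partial Q$, such that the density of $\psi_\#\rho$ takes values in $I'$ and $\fint_Q|\psi_\#\rho-1|^2\le\varepsilon$.
\end{maintheorem}

For $Q=[0,1]^d$ and $\rho=1_A/|A|$ this gives $|\psi(A)|\ge1-\varepsilon$, which is the expansion theorem of \cite{BSS14} in every dimension.

\subsection{Related Works}
Peled \cite{Peled} obtained the first quantitative results on rough isometries of Poisson processes on the line. The multi-scale method of \cite{BS} settled that case, and \cite{BSS18} developed it to construct Lipschitz embeddings of planar i.i.d.\ fields, leaving rough isometry to later work. We take from these papers the idea of measuring a defect by the probability that it can be matched, and of improving this probability by trying many translates. Independent Bernoulli subsets of a product of two regular trees are not roughly isometric \cite{LYZ}. Bijections between random samples of an interval, where close pairs force unbounded distortion, are studied in \cite{BBTZ}.

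Separated nets fall into continuum many bi-Lipschitz classes \cite{Mag}, and nets of sufficiently small discrepancy are equivalent to a lattice \cite{BK02}. Our proof of Theorem \ref{t:class}(ii) adapts the checkerboard argument of \cite{BK98,McM}.

Fischer and Kneuss \cite{FK} solved the prescribed Jacobian inequality in the plane, and G\'asp\'ar \cite{Gas} recently showed that every set of positive measure in $\R^d$ has a Lipschitz image with interior. These results do not give the two-sided pointwise bounds of Theorem \ref{t:equal}. Lemma \ref{l:conc} rests on duality and a weak type inequality, a combination used in related problems by Uy \cite{Uy} and by De Philippis and Rindler \cite{DPR}. The dyadic construction with a stopping rule in \S\ref{s:dyadic} is a variant of the one in \cite{BSS14}.

\subsection{Proofs of Theorem \ref{t:class}(i) and Theorem \ref{t:perc}}
\begin{proof}[Proof of Theorem \ref{t:class}(i)]
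Take $\Psi$ from Theorem \ref{t:transport}, and join $x\in X$ to $y\in Y$ if $|\Psi(x)-y|\le L$. This locally finite bipartite graph has a fractional perfect matching, hence a perfect matching by Hall's theorem. The matching is at bounded distance from $\Psi$, and both sets are uniformly discrete. So it is bi-Lipschitz with a deterministic constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:perc}]
The first claim is the case of range $[0,1]$. A Poisson process is roughly isometric to the set of $z\in\Z^d$ for which $z+[0,1)^d$ is occupied, and this set is a site percolation.
\end{proof}

\subsection{An Overview of the Proof of Theorem \ref{t:transport}}
After proving Theorem \ref{t:equal} in \S\ref{s:stretch}, we \emph{flatten} each point set in \S\ref{s:dyadic}. A map close to the identity carries its density exactly to Lebesgue measure, except on a sparse family of cubes called islands. Theorem \ref{t:equal} reduces an island to a residue of much smaller volume. Since the contrast is not increased, the residue is a pattern that the other set can contain, and it is much more likely to occur than the original island.

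It remains to move every residue onto a matching pattern by a volume-preserving map. We set up a multi-scale structure for this in \S\ref{s:multi}, estimate the matching probabilities in \S\ref{s:est} and the probabilities of bad cells in \S\ref{s:bad}, and construct the map in \S\ref{s:final}. One difficulty is that the flattening map depends on the whole configuration. We therefore resample each set on sparse random cubes, keeping the number of points in each cube fixed. This preserves the law, and it leaves independent randomness after we condition on the flattening map. Theorem \ref{t:class}(ii) is proved in \S\ref{s:contrast}.

\medskip\noindent\textbf{Notation and constants.}
We write $|S|$ for volume, $\#S$ for cardinality, $JF$ for the Jacobian of $F$, and $tQ$ for the concentric dilate of a cube. Densities are identified with measures. A map $F$ is a \emph{$\lambda$-map} if $\Lip(F-\id)\le\lambda$, and it is \emph{supported} in $S$ if it is the identity outside $S$. The constants $C,c>0$ depend only on $d$ and the two laws. We choose small parameters $\lambda,\eta,\varepsilon$ and a large power of two $r$, in this order. Constants denoted by $C_*$ may depend on $\lambda,\eta,\varepsilon$, but not on $r$. No constant depends on the level $k$ of the multi-scale structure.

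\section{The Stretching Maps}\label{s:stretch}
\subsection{Constant Jacobians}
For $x$ in a cube $Q$ let $\ell(x)$ be its distance to $\partial Q$. The following estimate is proved in Appendix \ref{s:app}.

\begin{lemma}\label{l:bog}
If $F$ has mean zero on $Q$ and $|F|+\ell|\nabla F|\le1$, then $F=\dv V$ for a field with $|V|\le C\ell$ and $|DV|\le C$.
\end{lemma}

\begin{lemma}\label{l:const}
If $\lambda$ is small, every $\lambda$-map on a cube $Q$ agrees on $\partial Q$ with a $C\lambda$-map of constant Jacobian.
\end{lemma}

\begin{proof}
Mollify the map at the scale of a regularized distance comparable to $\ell(x)$. This gives a $C\lambda$-map $F$ with the same boundary values and $|D^2F|\le C\lambda/\ell$. Let $j$ be the mean of $JF$. Lemma \ref{l:bog} gives $JF-j=\dv V$ with $|V|\le C\lambda\ell$ and $|DV|\le C\lambda$. Following Moser \cite{Moser}, put $\rho_t=j+t(JF-j)$. The fields $-V/\rho_t$ are $C\lambda$-Lipschitz and vanish on $\partial Q$, and their flow $T_t$ carries $\rho_0$ to $\rho_t$. Hence $F\circ T_1$ has Jacobian $j$.
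\end{proof}

\subsection{Proof of Theorem \ref{t:equal}}
We may take $Q=[0,1]^d$. In this subsection constants may also depend on $\kappa$ and $\varepsilon$. The first step is to compress the cube uniformly outside a given set.

\begin{lemma}\label{l:conc}
For every measurable $S\subset Q$ with $|S|\ge s>0$ there is a field $v_S$, vanishing on $\partial Q$, such that $\Lip v_S\le C(s)$ and $h_S:=1+\dv v_S$ is nonnegative and vanishes outside $S$.
\end{lemma}

\begin{proof}
For $F\in L^2(Q)$ let $\|F\|_*$ be the supremum of $\int F\dv v$ over the $1$-Lipschitz fields vanishing on $\partial Q$. Let $N$ be large, and consider the weakly compact convex subsets
\[
\{1+\dv v:\ v|_{\partial Q}=0,\ \Lip v\le N\}\qquad\text{and}\qquad\{h:\ 0\le h\le N1_S\}
\]
of $L^2(Q)$. We must show that they meet. Otherwise they are strictly separated by some $F$, so that $N\int_SF_++N\|F\|_*<\int F$. Normalize $\int F=1$.

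By the Hahn--Banach theorem there is a matrix-valued measure $M$ of mass at most $C/N$ with $\int F\dv v=\int Dv:dM$ for smooth compactly supported $v$. Taking $v$ to be a gradient gives $\Delta F=\sum\partial_i\partial_jM_{ij}$ in $Q$. Thus $F=P+u$, where $P=\sum\partial_i\partial_j\Delta^{-1}M_{ij}$ and $u$ is harmonic in $Q$. The weak type $(1,1)$ inequality for the operators $\partial_i\partial_j\Delta^{-1}$, applied to mollifications of $M$, gives $|\{x\in Q:|P|>1/4\}|\le C/N$.

Fix $s'$ with $|\{\ell\le s'\}|\le s/4$. For $\ell(x)>s'$ let $\zeta_x$ be a smooth radial probability density centred at $x$, of radius $s'/2$. Then $u(x)=\int F\zeta_x-\int P\zeta_x$. The last integral is at most $C(s)/N$ in absolute value. Lemma \ref{l:bog}, applied to $\zeta_x-1$, gives $|\int F\zeta_x-1|\le C(s)/N$. For large $N$ it follows that $F\ge1/2$ outside a set of measure $s/2$. Hence $\int_SF_+\ge s/4$, which contradicts $\int_SF_+<1/N$.
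\end{proof}

\begin{proof}[Proof of Theorem \ref{t:equal}]
We repeatedly push the density forward by maps $\id+\tau v$, with $\tau$ small and $\Lip v\le C$. Such a step divides the density carried by each point by $1+\tau\dv v+O(\tau^2)$.

First we move the range. Suppose that $I'=cI$ with $c>1$. Use $v=v_S$ with $S=\{\rho\ge1-\kappa/2\}$, whose measure is bounded below because $\rho$ is bounded and has mean $1$. Outside $S$ the density is multiplied by $e^{\tau+O(\tau^2)}$. On $S$ it is multiplied by at most this factor, and it stays above $1-\kappa$. So a range $e^tI$ becomes $e^{t+\tau}I$, up to a factor $1+O(\tau^2)$. If $c<1$, use $v=-v_S$ with $S=\{\rho\le1+\kappa/2\}$ in the same way. After $O(1/\tau)$ steps the range is $I'$, up to a factor $1+O(\tau)$.

Now suppose that $\int|\rho-1|^2>\varepsilon$. For some $s=s(\kappa,\varepsilon)>0$, both sets $S_\pm=\{\pm(\rho-1)>s\}$ have measure at least $s$. Use $v=v_{S_+}-v_{S_-}$. To first order this step lowers the density on $S_+$, raises it on $S_-$ and leaves it unchanged elsewhere. So the range grows by at most a factor $1+O(\tau^2)$. Since $\int h_{S_\pm}=1$, the integral $\int\rho^2$ decreases by
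\[
\tau\int\rho^2(h_{S_+}-h_{S_-})+O(\tau^2)\ge4s\tau+O(\tau^2).
\]
Hence this phase also ends after $O(1/\tau)$ steps.

The resulting maps are uniformly bi-Lipschitz. Take a uniform subsequential limit as $\tau\to0$. The densities converge weakly, which preserves the pointwise bounds and the $L^2$ bound.
\end{proof}

\section{Dyadic Cubes}\label{s:dyadic}
Assume from now until \S\ref{s:contrast} that $b/a=b'/a'$. The constructions of this section are applied separately to each of the two sets.

If the mean occupation number is $p$, rescale the lattice to have spacing $p^{1/d}/r$, and give each point mass $r^{-d}$. Partition space into \emph{unit cells} of $r^d$ sites each. Fix a nested system of dyadic cubes built from the unit cells, such that every bounded set lies in one of them. Let $\mu$ be the density obtained by spreading each point uniformly over its unit cell. It has expectation $1$ and takes values in $I_X=[a/p,b/p]$, or in the corresponding interval $I_Y$. The intervals $I_X$ and $I_Y$ are proportional, and this is our only use of the assumption on contrasts. Fix a small $\kappa>0$ such that both contain $[1-4\kappa,1+4\kappa]$ and lie in $[0,1/(4\kappa)]$.

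\subsection{Flattening}
Given disjoint dyadic cubes, called \emph{stopped}, we say that a map $\varphi$ \emph{flattens} a density $\rho$ if on each stopped cube, and on each unit cell outside them, $J\varphi$ equals the mean of $\rho$. A unit cell is \emph{blocked} if it lies in $9Q$ for some stopped cube $Q$.

\begin{proposition}\label{p:flat}
Let $\lambda$ be small.
\begin{enumerate}
\item[(i)] Let $\rho$ be a density of mean $1$ on a dyadic cube, constant on unit cells. There are stopped cubes of total volume at most $C\lambda^{-2}\|\rho-1\|_2^2$ and a $C\lambda$-map, fixing the boundary, which flattens $\rho$.
\item[(ii)] If $r$ is large then, on an extended probability space, there are stopped cubes and a $C\lambda$-map $\varphi$ of $\R^d$ with $\varphi(0)=0$ which flattens $\mu$, such that for every finite set $F$ of unit cells
\begin{equation}\label{e:peierls}
\P[\text{all cells of $F$ are blocked}]\le\exp(-c_1\lambda^2r^d\,\#F).
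\end{equation}
Here $c_1\in(0,1)$ depends only on $d$ and the two laws.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $e=(e^j)$ be the $2^d-1$ Haar functions on $[0,1]^d$, with values $\pm1$. For small $s>0$ take a smooth function $\zeta$, compactly supported in the interiors of the children of the cube and of mean $1$ on each, with $\|\zeta-1\|_2\le Cs^{1/2}$ and $|\nabla\zeta|\le C/s$. Choose smooth fields $v^j$, compactly supported in the open cube, with $\dv v^j=\zeta e^j$. For a dyadic cube $P$ let $e_P,\zeta_P,v_P$ be the rescaled versions, so that $\dv v_P=\zeta_Pe_P$. Put $\Delta_P=\fint_P\rho e_P$. We shall fix $s$ in terms of $d$, and then take $\lambda$ small.

\smallskip\noindent\textbf{Step 1: the construction.}
We choose coefficient vectors $y_P$ from the top down. Write $u_Q=\sum_{P\supsetneq Q}y_P\cdot v_P$, and maintain the identity $\int_QJ(\id+u_Q)=\int_Q\rho$. Let $k(Q,P)$ be the number of generations between $Q$ and $P$. On reaching a unit cell we do nothing further. On reaching a larger cube $Q$, we stop it if
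\[
S_Q:=\Big|\fint_QDu_Q\Big|+\sum_{P\supsetneq Q}2^{-k(Q,P)}|y_P|+|\Delta_Q|>\lambda .
\]
Otherwise $|Du_Q|\le C(s)\lambda$ on $Q$, since the second term controls the oscillation of $Du_Q$. Put $N(A)=\det(I+A)-1-\operatorname{tr}A$. The identity passes to the children of $Q$ provided that
\begin{equation}\label{e:y}
y_Q=\Delta_Q-\fint_Q(\dv u_Q)e_Q-\fint_QN(Du_Q+y_Q\cdot Dv_Q)e_Q .
\end{equation}
As $N$ vanishes to second order, the contraction principle gives a solution with $|y_Q|\le C(s)\lambda$. Put $y_Q=0$ for all cubes where no coefficient was chosen. Then $\id+\sum y_P\cdot v_P$ is a $C(s)\lambda$-map. Applying Lemma \ref{l:const} on each stopped cube and each remaining unit cell, we obtain a map which flattens $\rho$.

\smallskip\noindent\textbf{Step 2: the coefficients.}
Write $\hat y_Q=|Q|^{1/2}|y_Q|$ and $\hat\Delta_Q=|Q|^{1/2}|\Delta_Q|$. The second term in \eqref{e:y} is bounded by $C\sum_{P\supsetneq Q}|y_P||\fint_Q\zeta_Pe_Q|$. The Haar coefficients of $\zeta$ in generation $k\ge1$ have $\ell^2$ norm at most $C\min(s^{1/2},2^{-k}/s)$. Since $e_Q$ has mean zero, the third term is bounded by $C(s)\lambda\sum_{P\supset Q}2^{-k(Q,P)}|y_P|$. Hence $\hat y\le\hat\Delta+K\hat y$, for a nonnegative matrix $K$ which does not depend on $\rho$, is supported on pairs $Q\subset P$, and satisfies
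\[
\Big(\sum_{Q:\,k(Q,P)=k}K(Q,P)^2\Big)^{1/2}\le C\min(s^{1/2},2^{-k}/s)+C(s)\lambda2^{-k}.
\]
Choose $s$ and then $\lambda$ so that these bounds sum over $k\ge0$ to at most $1/2$. Each cube has one ancestor per generation, so $K^T$ has norm at most $1/2$ on both $\ell^2$ and $\ell^1$.

\smallskip\noindent\textbf{Step 3: the stopped cubes.}
Let $\cS$ be a family of disjoint dyadic cubes of total volume $V$, and suppose that all of them are stopped. For $Q\in\cS$ choose a signed matrix unit $\sigma_Q$ which picks out the largest entry of $\fint_QDu_Q$, and let $\Sigma=\sum\sigma_Q1_Q$. Then
\[
\lambda V\le\sum_{Q\in\cS}|Q|S_Q\le C\sum_P\gamma_P\hat y_P+\sum_{Q\in\cS}|Q|^{1/2}\hat\Delta_Q,
\]
where
\[
\gamma_P=|P|^{-1/2}\Big(\Big|\int\Sigma:Dv_P\Big|+\sum_{Q\in\cS,\,Q\subsetneq P}2^{-k(Q,P)}|Q|\Big).
\]
We have $\|\gamma\|_2^2\le CV$. For the first part of $\gamma$ this is Bessel's inequality for the smooth mean-zero bumps $|P|^{-1/2}Dv_P$, and for the second it follows by treating each generation $k$ separately. Also, $\Sigma$ contributes to $\gamma_P$ only through the cubes $Q\subsetneq P$, so $\|\gamma\|_1\le C\sum_{Q\in\cS}|Q|^{1/2}\le CV$. Applying $(I-K^T)^{-1}$ to $\gamma$, we get
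\begin{equation}\label{e:dual}
\lambda V\le\sum_P\Gamma_P\hat\Delta_P,\qquad\Gamma\ge0,\quad\|\Gamma\|_2^2\le CV,\quad\|\Gamma\|_1\le CV,
\end{equation}
where $\Gamma$ depends only on $\cS$ and the choice of the $\sigma_Q$. The Cauchy--Schwarz inequality now proves (i).

For (ii), apply the construction to $\mu/\bar\mu$ on a large dyadic cube, where $\bar\mu$ is the mean of $\mu$, and multiply the map by $\bar\mu^{1/d}$. The event $|\bar\mu-1|\le\lambda$ has probability tending to $1$. On it, \eqref{e:dual} holds up to a factor $2$ with the Haar coefficients of $\mu$. Its right side is then a convex function of the occupation numbers, with Lipschitz constant at most $Cr^{-d/2}V^{1/2}$ and mean at most $Cr^{-d/2}V$. Recall that a convex $1$-Lipschitz function of independent $[0,1]$-valued variables exceeds its mean by $t$ with probability at most $e^{-t^2/2}$ \cite[Theorem 6.10]{BLM}. Summing over the $C^{\#\cS}$ choices of the $\sigma_Q$, we find that $\cS$ is stopped with probability at most $\exp(-c\lambda^2r^dV)$.

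If $F$ is blocked, choose for each of its cells a stopped cube that blocks it. These cubes have total volume at least $c\,\#F$. Summing over the choices bounds the probability by
\[
e^{-c\lambda^2r^d\#F}\prod_{u\in F}\Big(1+\sum_{Q:\,u\subset9Q}e^{-c\lambda^2r^d|Q|}\Big),
\]
which gives \eqref{e:peierls}. Finally, translate the maps so that they fix $0$, and take a subsequential limit in law as the large cube exhausts $\R^d$. By \eqref{e:peierls} the size of the stopped cube at a given point is tight, so all the stated properties pass to the limit.
\end{proof}

\subsection{Marks and Islands}
We call the configuration, together with $\varphi$ and the stopped cubes, the \emph{background}. Independently of it, \emph{mark} each unit cell with probability $q=e^{-r^d}$. Consider the maximal dyadic cubes $W$ for which $9W$ is entirely marked. In each of them, \emph{resample} the occupation numbers conditionally on their sum. The new configuration has the same i.i.d.\ law, and from now on $X$ (or $Y$) and $\mu$ refer to it. We attach a mark variable to each unit cell, and independent resampling variables to each dyadic cube. The \emph{variables in} a set are those attached to cubes contained in it.

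An \emph{island} is a maximal cube among the stopped and the resampled cubes. A unit cell is \emph{bad} if it is blocked or marked. Then $J\varphi=\mu$ outside the islands. Every island $Q$ satisfies $|\varphi(Q)|=\mu(Q)$, and all unit cells of $9Q$ are bad.

\subsection{Reducing the Islands}\label{s:reduce}
The mean $\bar\mu$ of $\mu$ on an island $Q$ is within $\kappa$ of $1$ if $\lambda$ is small. Apply Theorem \ref{t:equal} to $\mu/\bar\mu$ on $Q$ without changing the range. This gives a $C_*$-bi-Lipschitz map $\psi_Q$. Let $\rho$ be the average of $(\psi_Q)_\#\mu$ over unit cells. Now apply Proposition \ref{p:flat}(i) to $\rho/\bar\mu$, and call the resulting map $\chi_Q$ and its stopped cubes \emph{residual}. If the $L^2$ bound in Theorem \ref{t:equal} was taken small enough, the residual cubes have total volume at most $\varepsilon|Q|$. We make these choices as functions of the configuration in $Q$, commuting with translations.

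Outside the islands put $\rho=\mu$. Let $\hat\rho$ be obtained from $\rho$ by averaging over each residual cube. On an island $Q$, let $G$ be $\chi_Q$ followed by the map that Lemma \ref{l:const} associates with $\varphi|_Q$. Elsewhere let $G=\varphi$. Then $\varphi$ and $G$ are $C_1\lambda$-maps for a constant $C_1$, and $JG=\hat\rho$. We record three facts.
\begin{enumerate}
\item[(R1)] The density $\rho$ takes values in the same interval as $\mu$.
\item[(R2)] The measure $\sigma=G_\#\rho$ equals Lebesgue measure outside the images of the residual cubes. Each of these images has $\sigma$-measure equal to its volume.
\item[(R3)] The measure $\sigma$ is a sum of measures $\sigma_x$, one for each point $x$ of the configuration, each of mass $r^{-d}$ and with support of diameter at most $C_*$.
\end{enumerate}

\section{The Multi-scale Structure}\label{s:multi}
\subsection{Scales and Shifts}
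Put
\[
\alpha=120d,\qquad\beta=4\alpha^2d,\qquad n_0=8\alpha^2,\qquad m=2^d(\alpha\beta+1),
\]
\[
L_0=r^{2d},\qquad M_k=L_k^{10d},\qquad L_{k+1}=L_k^\alpha=M_k^{12},\qquad g_k=2^{-d}\log L_k .
\]
A \emph{$k$-cell} is a dyadic cube whose side is $L_k$ unit cells long. Its \emph{children} are now the $(k-1)$-cells in it. We identify cells with their images under the flattening map, and fix a constant $A\ge10$ such that they have diameter at most $AL_k/10$.

A \emph{$k$-shift} is a volume-preserving $L_k^{-1}$-map of $\R^d$ which moves no point by more than $M_k^9$. Shifts with disjoint supports combine into a single shift. The \emph{$\ell$-clusters} of a family of cells are the components obtained by joining cells at distance at most $\ell$.

\begin{lemma}\label{l:shift}
Let $P\subset\R^d$ have diameter at most $n\ell$, where $n\ge1$, and let $|t|\le c\ell/(nL_k)$. There is a volume-preserving $L_k^{-1}$-map which equals $x\mapsto x+t$ within distance $\ell/10$ of $P$, is supported within distance $\ell/3$ of $P$, and moves points by at most $Cn|t|$.
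\end{lemma}

\begin{proof}
Assume $0\in P$. Let $\zeta$ equal $1$ within distance $\ell/5$ of $P$ and vanish beyond distance $\ell/3$, with $|\nabla^j\zeta|\le C\ell^{-j}$ for $j=1,2$. Take the time-one flow of the divergence-free field $v_i=(d-1)^{-1}\sum_j\partial_j\big(\zeta\cdot(t_ix_j-t_jx_i)\big)$. This field equals $t$ where $\zeta=1$, and $|v|+\ell|Dv|\le Cn|t|$.
\end{proof}

\subsection{Good and Bad Cells}
Every cell is labelled good or bad. A cell is \emph{clean} if it is good and has no bad child; for $0$-cells, clean just means good. Good cells have weight $w=0$. The weights of bad cells involve a constant $B\ge1$ and a parameter $\theta=C\varepsilon/\eta$, both fixed in \S\ref{s:est}. We choose $\varepsilon$ so that $m\theta\le c_1\lambda^2/2$.

A $0$-cell is bad if it contains $n\ge1$ bad unit cells, and then its weight is $\theta r^dn+B$. For a $(k+1)$-cell $z$, let $N(z)$ be the number of its bad children and $W(z)$ their total weight. The cell is good if the following hold.
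\begin{enumerate}
\item[(G1)] $W(z)\le g_k$.
\item[(G2)] At most $n_0$ children of $z$ are not clean.
\item[(G3)] $z$ is \emph{stocked}, in the sense of Definition \ref{d:stock} below.
\end{enumerate}
Otherwise $z$ is bad, and has weight
\begin{equation}\label{e:weight}
w(z)=(W(z)-g_k)_++B(1+N(z)).
\end{equation}

\subsection{Sources and Served Zones}
Condition (G3) will say that $z$ contains a partner for every light defect that the other set might have. We give the definitions for the cells of $Y$; those for $X$ are symmetric. Write $\varphi$ and $\mu_Y$ for the flattening map and the density of $Y$.

\begin{definition}
A \emph{$k$-source} consists of the following deterministic data.
\begin{enumerate}
\item A configuration on the lattice of $X$, with occupation numbers in $\{a,\dots,b\}$.
\item Disjoint islands, and a set of bad unit cells which covers $9Q$ for every island $Q$. Each island is a cube whose side is a power of two in unit cells, with mean density within $\kappa$ of $1$. These data determine $\rho$ and $\hat\rho$ as in \S\ref{s:reduce}.
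\item Labels for the $j$-cells, $j\le k$. A $0$-cell is bad exactly when it contains a bad unit cell, and every cell violating (G1) or (G2) is bad. Weights are defined as above.
\item Two $(C_1\lambda+20/L_k)$-maps $f$ and $G$ which agree outside the interiors of the islands, with $JG=\hat\rho$.
\end{enumerate}
The cells and islands of a source are identified with their images under $f$, and $\sigma=G_\#\rho$.
\end{definition}

Every source satisfies (R1)--(R3). The set $X$ itself is a source, with $f$ its flattening map. A volume-preserving map $h$ acts on sources by replacing $(f,G)$ with $(h\circ f,h\circ G)$. Applying two $k$-shifts to a $(k+1)$-source gives a $k$-source.

A \emph{$k$-zone} of $Y$ is a finite union of $k$-cells of $Y$. In the next definition, $D$ is a constant of type $C_*$, fixed in \S\ref{s:base}.

\begin{definition}\label{d:serve}
A $0$-zone $Z$ is \emph{served} for a source if no island of the source and no bad unit cell of $Y$ meets $\partial Z$, and some $D$-bi-Lipschitz homeomorphism $\Theta$ supported in $Z$ satisfies
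\[
\Theta_\#(\sigma|_Z)\approx_D(\varphi_\#\mu_Y)|_Z .
\]
A $(k+1)$-zone $Z$ is \emph{served} if there are a composition $h$ of two $k$-shifts supported within distance $L_{k+1}/10$ of $Z$, and $k$-zones $Z_i\subset Z$ at mutual distances at least $L_k$ and at distance at least $M_k^7$ from $\partial Z$, such that the following hold after $h$ is applied to the source.
\begin{enumerate}
\item[(S1)] Each $Z_i$ is served.
\item[(S2)] Every bad $k$-cell of $Y$ in $Z$ lies in some $Z_i$.
\item[(S3)] Every bad $k$-cell of the source within distance $M_k^7$ of $Z$ has its $L_k$-neighbourhood in some $Z_i$.
\end{enumerate}
\end{definition}

By induction, a served $k$-zone remains served if we apply to the source a map which is the identity within distance $L_k$ of the zone. We use this locality without further comment.

\begin{definition}\label{d:stock}
A \emph{request} in a $(k+1)$-cell $z$ of $Y$ is a $k$-source together with a set $\cA$ of at most $2^dn_0$ of its bad $k$-cells, of total weight at most $\log L_k$, such that $\cA$ has diameter at most $M_k^3$, lies in $z$ at distance at least $M_k^3$ from $\partial z$, and is at distance at least $M_k^2$ from all other bad $k$-cells of the source.

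The cell $z$ is \emph{stocked} if for every request there are a vector $|t|\le M_k$ and a $k$-zone which is served for the source translated by $t$, contains the $L_k$-neighbourhood of $\cA+t$, and lies within distance $M_k$ of $\cA+t$.
\end{definition}

These definitions are not circular, since serving a $k$-zone involves the labels of $Y$ only at levels below $k$. Given the background, whether a zone is served for a fixed source depends only on the finitely many variables in the zone. Likewise the label and weight of a cell depend only on the variables in it. In particular, distinct $k$-cells are conditionally independent. Write $\P_0$ and $\E_0$ for conditioning on the background of $Y$, and call a cell \emph{calm} if $\P_0[\text{it is clean}]\ge1/2$. We use two properties of a calm $(k+1)$-cell.
\begin{enumerate}
\item[(C1)] Any given set of its children are all good with $\P_0$-probability at least $1/2$.
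\item[(C2)] At most $4n_0$ of its children are not calm.
\end{enumerate}
Indeed, more than $4n_0$ such children would make (G2) fail with probability above $1/2$.

\section{Estimates on the Serving Probability}\label{s:est}
Two $k$-sources are \emph{$\delta$-close near} a $k$-zone $Z$ if there is a union of $k$-cells, containing every cell which either source places within distance $L_k$ of $Z$, on which the following holds: they have the same configuration, bad unit cells and labels, the same islands are contained in it, and their maps $f$ and $G$ differ by at most $\delta$.

\begin{proposition}\label{p:serve}
Consider a $k$-source, a finite set $\cA$ of its bad $k$-cells, and a finite union $E$ of $k$-cells of $Y$. Let $Z=Z(\cA,E)$ be the union of the $k$-cells of $Y$ within distance $AL_k$ of $\cA\cup E$. Suppose that
\begin{enumerate}
\item[(H1)] every bad $k$-cell of the source within distance $L_k$ of $Z$ belongs to $\cA$;
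\item[(H2)] every $k$-cell of $Y$ in $Z$ which is not calm lies in $E$.
\end{enumerate}
Then there is an event, determined by the variables in $Z$ and of $\P_0$-probability at least
\[
\exp\big(-w(\cA)-\gamma_k|E|\big),\qquad\gamma_k=Cr^d+\sum_{j<k}L_j^{-1},
\]
on which $Z$ is served for every $k$-source that is $(L_k|Z|)^{-1}$-close to the given one near $Z$.
\end{proposition}

The set $E$ allows us to overwrite defects of the background. Since the estimate is uniform over close sources, only finitely many requests will have to be considered in \S\ref{s:bad}.

\subsection{The Base Case}\label{s:base}
Let $k=0$. We pull everything back by $\varphi$, so that the cells of $Y$ are true cubes. Lebesgue measure becomes the density $\tau=J\varphi$, and $\sigma$ becomes a measure $\tilde\sigma$.

If an island $Q$ of the source meets $Z$, then $9Q$ is covered by $\cA$. This follows from (H1), because the $0$-cells meeting $9Q$ are bad and form a connected family. In the same way, (H2) shows that $9Q\subset E$ for every stopped cube $Q$ of $Y$ which meets $Z$. Let $K_i$ be the images under $\varphi^{-1}\circ G$ of the residual cubes of the islands meeting $Z$, and let $K=\bigcup K_i$. Then $\tilde\sigma=\tau$ on $Z\setminus K$, and $\tilde\sigma(K_i)=\tau(K_i)$. Also $|K|\le C\varepsilon n$, where $n$ is the number of bad unit cells in $\cA$.

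\smallskip\noindent\textbf{Step 1: the set to be marked.}
Consider all cubes $S$, at least as large as a unit cell, with $|K\cap S|>\eta|S|$. Let $O$ be the union of $E$ and the unit cells meeting such a cube. The maximal inequality gives
\begin{equation}\label{e:O}
|O|\le C\varepsilon n/\eta+|E| .
\end{equation}
The islands smaller than $S$ contribute at most $C\varepsilon|S|$ to $|K\cap S|$, and at most $C$ larger islands meet $S$. So one of the latter, $Q$, satisfies $|S|\le C\varepsilon|Q|/\eta$, and $S$ lies in the image of $3Q$. Hence $O$ is at distance at least $L_0$ from $\partial Z$.

Let $\cW$ be the family of maximal dyadic cubes $W$ with $9W\subset O$, and let $U$ be their union. Cubes of $\cW$ which touch have comparable sizes. By maximality $20W\not\subset O$, and so $|K\cap20W|\le C\eta|W|$. The distance from $K_i$ to the complement of $O$ is at least $c\eta^{-1/d}\operatorname{diam}K_i$. Thus $K_i$ lies well inside $U$, and its diameter is at most $C\eta^{1/d}$ times the side of any $W\in\cW$ that it meets. Every stopped cube of $Y$ meeting $Z$ lies in a cube of $\cW$. Therefore $\tau(W)$ is the background mass of $W$, for each $W\in\cW$.

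Our event will require that the marked cells in $Z$ be exactly those of $O$. Then $\cW$ is the family of resampled cubes in $Z$, and $\mu_Y=\tau=\tilde\sigma$ on $Z\setminus U$. It remains to choose the outcome of the resampling.

\smallskip\noindent\textbf{Step 2: balancing the cubes.}
The difference $\tilde\sigma(W)-\tau(W)$ comes from the sets $K_i$ which cross $\partial W$. Each $K_i$ lies in a small ball, which meets a bounded family of cubes of $\cW$ connected through common faces. Routing the contribution of $K_i$ through these faces, we find antisymmetric numbers $t_{WW'}$, indexed by the pairs sharing a face, with
\[
\tilde\sigma(W)-\tau(W)=\sum_{W'}t_{WW'},\qquad|t_{WW'}|\le C\eta|W| .
\]
Choose disjoint cubes of size comparable to $W$, centred on the common faces and each contained in $W\cup W'$. Within such a cube, a $\lambda$-map which bends the face can carry volume $c\lambda|W|$ across it in either direction. Since $\tilde\sigma\ge1/2$ outside $K$, it carries $\tilde\sigma$-mass at least $(c\lambda-C\eta)|W|$. If $\eta$ is small compared with $\lambda$, the intermediate value theorem lets us carry exactly $t_{WW'}$. We obtain a $\lambda$-map $\Theta_1$, supported in $U$, with $(\Theta_1)_\#\tilde\sigma(W)=\tau(W)$ for all $W\in\cW$.

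\smallskip\noindent\textbf{Step 3: restoring the range.}
We have $(\Theta_1)_\#\tilde\sigma=(G_1)_\#\rho$, where $G_1=\Theta_1\circ\varphi^{-1}\circ G$ is a $C\lambda$-map. For $W\in\cW$, Lemma \ref{l:const} gives a map $F$ which agrees with $G_1^{-1}$ on $\partial W$ and has constant Jacobian $j=1+O(\lambda)$. The map $F^{-1}\circ G_1^{-1}$ fixes $\partial W$ and carries $(G_1)_\#\rho|_W$ to the density $j\,\rho\circ F$. By (R1) this density takes values in $jI_X$, and its mean is $1+O(\lambda)$. The intervals $jI_X$ and $I_Y$ are proportional, so Theorem \ref{t:equal} moves the range into $I_Y$. Altogether we have a $C$-bi-Lipschitz map $\Theta$, supported in $U$, such that $\Theta_\#\tilde\sigma$ takes values in $I_Y$ on $U$ and gives mass $\tau(W)$ to each $W$.

\smallskip\noindent\textbf{Step 4: rounding to points.}
In this step we measure mass in units of $r^{-d}$. We claim that there is a sum $\pi$ of unit point masses such that
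\begin{equation}\label{e:atoms}
\tilde\sigma'|_U\approx_{C_*}\pi
\end{equation}
for the measure $\tilde\sigma'$ of every close source. By (R3), $\tilde\sigma$ is a sum of unit masses $\tilde\sigma_x$ whose supports have diameter at most some $D_1=C_*$, which we take larger than the diameter of a unit cell. Call $x$ \emph{peripheral} if this support is within distance $2D_1$ of $\partial U$. Every other $\tilde\sigma_x$ lies either outside $U$ or inside it, and in the second case we replace it by a point mass.

Call the unit cells of $U$ touching $\partial U$ \emph{rim cells}, and join two of them if their distance is at most $10D_1$. Attach each peripheral $x$ to a nearest rim cell. For a rim cell $u$, let $s_u$ be $\tilde\sigma(u)$ plus the mass which the points attached to $u$ have in the non-rim cells of $U$. The rim cells miss $K$, so $s_u\ge cr^d$.

The sum of $s_u$ over a component of rim cells is an integer. To see this, let $\Gamma$ be the part of $\partial U$ adjacent to the component. It is a cycle, so there is a compactly supported integer-valued function $\omega$ which has the same jumps as $1_U$ across $\Gamma$ and no other jumps. If $x$ is attached to this component, then $\omega-1_U$ is constant on the support of $\tilde\sigma_x$. For every other $x$, the function $\omega$ is constant there. Hence, modulo $1$,
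\[
\sum_us_u\equiv\int\omega\,d\tilde\sigma=\int\omega\,\tau\equiv0 .
\]
The equality holds by (R2), as no image of a residual cube meets $\partial U$. The last congruence holds because $\tau$ has integer mass on the stopped cubes and on the unit cells outside them, and $\partial U$ cuts none of these.

Choose a rooted spanning tree of each component, and round down the sums of $s_u$ over its subtrees. This gives integers $n_u$ such that $s-n$ is the divergence of a flow of size at most $1$ on each edge. The degrees are at most $C_*$ and $s_u\ge cr^d$. So $n_u\ge0$, and the flow can be realized by moving mass across single edges. Placing $n_u$ points in $u$ proves \eqref{e:atoms} for the given source.

For a close source, use the same peripheral points and attachments. The numbers $s_u$ change in total by at most $Cr^d|Z|\cdot(L_0|Z|)^{-1}<1$. Their sum over each component is again an integer, and is therefore unchanged. So the same $n_u$ work, with flows of size at most $2$. This proves the claim.

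By \eqref{e:atoms} and Step 3, the points of $\Theta_\#\pi$ can be assigned fractionally to sites of $U$ within distance $C_*$, in such a way that each site receives a mass in $[a',b']$ and each $W$ receives the integer mass $\tau(W)$. These are the constraints of a network flow with integer capacities, so there is also an integral assignment. It defines a possible outcome of the resampling, and for this outcome $\Theta_\#(\tilde\sigma'|_Z)\approx_{C_*}\mu_Y|_Z$ for every close source. Conjugating by $\varphi$ shows that $Z$ is served, and fixes the constant $D$.

\smallskip
The required marks and outcome have probability at least $q^{C|O|}(1-q)^{C|Z|}e^{-Cr^d|O|}$. Since $qL_0^d\le1$, the middle factor costs at most $C$ in the exponent for each $0$-cell of $\cA$ or $E$. By \eqref{e:O} the probability is at least $\exp(-Cr^d\varepsilon n/\eta-C\#\cA-Cr^d|E|)$. This is the stated bound, with $\theta=C\varepsilon/\eta$ and $B\ge C$. \qed

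\subsection{The Induction Step}
Assume the proposition at level $k$, and let $\cA,E,Z$ be given at level $k+1$. Write $L,M,g$ for $L_k,M_k,g_k$. Let $n_E$ be the number of $(k+1)$-cells in $E$. Call a cell of $\cA$ \emph{dense} if it has more than $L^{d+1}$ bad children, and let $n_D$ be the number of dense cells. At most $C(\#\cA+n_E)$ cells of level $k+1$, of the source or of $Y$, lie near $Z$.

\smallskip\noindent\textbf{Step 1: clearing the boundary.}
By (H1), the bad $k$-cells of the source within distance $L_{k+1}/2$ of $\partial Z$ have good parents. So their $M^9$-clusters near $\partial Z$ have at most $C$ members. The $2M^7$-neighbourhood of $\partial Z$ fills at most a fraction $C/M$ of any ball of radius $M^8$. Hence each such cluster can be translated, by a vector of length at most $M^8$, to distance more than $2M^7$ from $\partial Z$. Lemma \ref{l:shift} gives a $k$-shift $h_1$ which does this for all of them. Apply it to the source.

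\smallskip\noindent\textbf{Step 2: clusters.}
Consider the bad $k$-cells of the source lying in $Z$, the children of $E$, and the $k$-cells of $Y$ in $Z$ which are not calm. Form their $M^2$-clusters. Call a cluster \emph{rigid} if it contains a child of a dense cell or of $E$. By (H2) and (C2), a ball of radius $L_{k+1}$ contains at most $CL^{d+1}$ of these cells which are not such children. So each non-rigid cluster has at most $CL^{d+1}$ members and diameter at most $M^3$, and each member of a rigid cluster is within distance $M^3$ of a dense cell or of $E$.

Let $\cA'$ consist of the source cells in rigid clusters, and let $E'$ be the union of the cells of $Y$ in them. By (C2),
\[
|E'|\le|E|+CL^d(n_D+n_E).
\]
The pair $(\cA',E')$ satisfies (H1) and (H2) at level $k$. So the \emph{rigid zone} $Z(\cA',E')$ is served with probability at least $\exp(-w(\cA')-\gamma_k|E'|)$.

\smallskip\noindent\textbf{Step 3: trying translates.}
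Let $\mathcal C\ne\emptyset$ be the set of source cells in a non-rigid cluster. We can choose
\begin{equation}\label{e:tries}
L^{5d^2}\text{ vectors }|t|\le M\text{ whose zones }Z(\mathcal C+t,\emptyset)\text{ are at mutual distances at least }L.
\end{equation}
Indeed, each choice excludes a set of vectors of volume at most $C(\#\mathcal C)^2L^d\le CL^{3d+2}$, while $M^d=L^{10d^2}$. These zones lie in at most $C$ cells of level $k+1$, all of them calm. Discard the at most $C$ zones which contain a $k$-cell that is not calm. For each remaining $t$ the induction hypothesis, applied to the translated source, gives an event $\mathcal E_t$ of probability at least $e^{-w(\mathcal C)}$.

Let $\mathcal G_t$ be the event that all $k$-cells in the zone of $t$ are good. Different zones are independent, and $\prod_t\P_0[\mathcal G_t]\ge c$ by (C1). We distinguish between the case where exactly one $\mathcal G_t$ fails and the case where none does. This gives
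\begin{align*}
\P_0\Big[\bigcup_t\Big(\mathcal E_t\cap\bigcap_{s\ne t}\mathcal G_s\Big)\Big]
&\ge c\Big(\sum_t\P_0[\mathcal E_t\setminus\mathcal G_t]+1-e^{-\sum_t\P_0[\mathcal E_t\cap\mathcal G_t]}\Big)\\
&\ge\exp\big(-(w(\mathcal C)-2^dg)_+-C\big),
\end{align*}
since there are more than $L=e^{2^dg}$ values of $t$.

\smallskip\noindent\textbf{Step 4: the event.}
We require the event for the rigid zone, the event of Step 3 for each $\mathcal C$, and that all $k$-cells of $Z$ outside the rigid zone and the retained trial zones be good. These events are independent. By (C1), the last has probability at least $e^{-C(\#\cA+n_E)}$.

When they all hold, Lemma \ref{l:shift} gives a $k$-shift $h_2$ which translates a neighbourhood of each $\mathcal C$ by a successful vector $t$, and is the identity near the rigid zone. Then $h=h_2\circ h_1$, together with the rigid zone and the successful zones, satisfies Definition \ref{d:serve}. The same is true for every close source. Indeed, $h$ at most doubles the distance between two sources, we have $2(L_{k+1}|Z|)^{-1}\le(L|Z_i|)^{-1}$, and the margins in (S3) are much larger than this distance.

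It remains to add up the exponents. Each $\mathcal C$ has at most $2^d$ parents $z$, so
\[
(w(\mathcal C)-2^dg)_+\le\sum_z(w(\mathcal C\cap z)-g)_+ .
\]
The function $x\mapsto(x-g)_+$ is superadditive. So a parent with no child in $\cA'$ contributes at most $(W(z)-g)_++CN(z)$ in total. The other parents number at most $C(n_D+n_E)$, and each contributes at most $g$ more than this. A parent outside $\cA$ is good, and for it $(W(z)-g)_+=0$ and $N(z)\le n_0$. Since $\gamma_k\le CL^{1/2}$, the total exponent is at most
\[
\sum_{z\in\cA}\big((W(z)-g)_++CN(z)+C\big)+L^{d+1}(n_D+2n_E)+\gamma_k|E| .
\]
Now $L^{d+1}n_D\le\sum_{z\in\cA}N(z)$ and $2L^{d+1}n_E\le|E|/L$. By \eqref{e:weight}, the total is at most $w(\cA)+\gamma_{k+1}|E|$ if $B$ is a large enough constant. This proves Proposition \ref{p:serve}. \qed

\section{Bounding the Probability of Bad Cells}\label{s:bad}
\begin{lemma}\label{l:stock}
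For every background and every $(k+1)$-cell $z$,
\[
\P_0[z\text{ satisfies (G2) but is not stocked}]\le e^{-L_k}.
\]
\end{lemma}

\begin{proof}
Write $L=L_k$. If more than $L^2$ children of $z$ are not calm, then (G2) already has probability at most $e^{-L}$. So suppose that there are at most $L^2$ such children.

Given a request, translate the coordinates of its source by a vector of its $k$-grid so that $\cA$ contains a fixed cell. Record the set $\cA$ and, on the at most $C$ cells within distance $CL$ of $\cA$, all the discrete data and the maps $f,G$ up to an error $\delta=L^{-d-2}$. The maps are uniformly Lipschitz, so the number of possible records is at most $\exp(C(L/\delta)^d)=\exp(CL^{d^2+3d})$.

Pick one request for each record, and choose translates as in \eqref{e:tries}. At most $L^2$ of their zones contain a cell which is not calm. Each of the others has volume at most $CL^d$. By Proposition \ref{p:serve}, with probability at least $1/L$ it is served for all the correspondingly translated requests with this record. These events are independent, so they all fail with probability at most $\exp(-L^{5d^2-1}/2)$. Since $5d^2-1>d^2+3d$, a union bound finishes the proof.
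\end{proof}

\begin{proposition}\label{p:bad}
Almost surely, for all large $k$, no bad $k$-cell of $X$ or $Y$ lies within distance $L_{k+2}$ of the origin.
\end{proposition}

\begin{proof}
For a unit cell $u$ let $x_u$ be the indicator that it is blocked. For a function $F$ of the background attached to a cell, write $F\preceq t$ if $F$ is bounded by a multilinear polynomial in the variables $x_u$ of that cell, with nonnegative coefficients, whose value at $x_u\equiv\exp(-c_1\lambda^2r^d)$ is at most $t$. Such bounds can be added, and they can be multiplied over disjoint cells. By \eqref{e:peierls}, the polynomial has expectation at most $t$. We show by induction that every $k$-cell $z$ satisfies
\begin{equation}\label{e:ind}
F_k(z):=\E_0\big[e^{mw(z)}1_{\{z\text{ bad}\}}\big]\preceq L_k^{-\beta}.
\end{equation}
For $k=0$ we have $F_0(z)\le e^{mB}\big(\prod_u(1+(q+x_u)e^{m\theta r^d})-1\big)$. As $m\theta\le c_1\lambda^2/2$ and $L_0=r^{2d}$, this gives \eqref{e:ind} for large $r$.

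Assume \eqref{e:ind} up to level $k$, and put $L=L_k$. A $k$-cell is not clean only if it or one of its children is bad. So the conditional probability of this event is $\preceq L^{-\beta}+L^{d-\beta/\alpha}\le L^{-\beta/(2\alpha)}$. A $(k+1)$-cell $z$ has at most $L^{\alpha d}=L^{\beta/(4\alpha)}$ children, and they are conditionally independent. We split $F_{k+1}(z)$ into three parts.

\smallskip\noindent\textbf{Case 1:} (G1) fails. By \eqref{e:weight}, the contribution is at most
\[
e^{mB-mg_k}\prod_{y\text{ child of }z}\big(1+e^{mB}F_k(y)\big)\preceq2e^{mB}L^{-\alpha\beta-1}.
\]
\textbf{Case 2:} (G1) holds and (G2) fails. If $n$ children are not clean, then $w(z)\le B(1+n)$. The contribution is
\[
\preceq\sum_{n>n_0}e^{mB(1+n)}L^{-n\beta/(4\alpha)}\le CL^{-2\alpha\beta}.
\]
\textbf{Case 3:} only (G3) fails. By Lemma \ref{l:stock}, the contribution is at most $e^{mB(1+n_0)}e^{-L}$.

\smallskip
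For large $r$ the three bounds sum to at most $L^{-\alpha\beta}$, which proves \eqref{e:ind}. At most $CL_k^{\alpha^2d}$ cells of level $k$ lie within distance $L_{k+2}$ of the origin. So for almost every background, the conditional probabilities that one of them is bad are summable in $k$. The Borel--Cantelli lemma completes the proof.
\end{proof}

\section{Proof of Theorem \ref{t:transport}}\label{s:final}
Fix realizations of $X$ and $Y$ for which the conclusion of Proposition \ref{p:bad} holds for $k\ge k_0$. Let $\varphi_X,\varphi_Y$ be their flattening maps. A volume-preserving map $H$ turns $X$ into a source for $Y$, and its inverse turns $Y$ into a source for $X$. We use $H$ to compare the positions of cells and zones of the two sets.

Let $K>k_0$, and put $R_K=L_{K+1}$ and $R_k=R_{k+1}-10AL_{k+1}$. A \emph{$k$-arrangement} consists of a volume-preserving map $H$, such that $H^{\pm1}$ are $10L_k^{-1}$-maps, and finitely many served $k$-zones of $X$ and of $Y$, at mutual distances at least $L_k/2$. We require that every bad $k$-cell meeting the ball $B(0,R_k)$ be \emph{covered}. This means that it lies in a zone of its own set, or has its $L_k$-neighbourhood in a zone of the other set. The identity map with no zones is a $K$-arrangement.

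\begin{lemma}\label{l:down}
Every $(k+1)$-arrangement gives rise to a $k$-arrangement.
\end{lemma}

\begin{proof}
Write $M=M_k$. Each zone comes with a map $h$ and smaller zones $Z_i$, as in Definition \ref{d:serve}. The maps $h$ have disjoint supports. We apply them all, composing $H$ on the left for the zones of $Y$, and $H^{-1}$ on the left for the zones of $X$. The zones $Z_i$ are now served.

Call a bad $k$-cell in $B(0,R_{k+1}-5AL_{k+1})$ \emph{free} if the $Z_i$ do not cover it. Consider a free cell $x$ of $X$; the situation for $Y$ is symmetric. By (S2), $x$ is not in an old zone of $X$. By (S3), it is at distance more than $M^7$ from all old zones of $Y$. Since the bad $(k+1)$-cells were covered, we obtain three facts.
\begin{enumerate}
\item The parent of $x$ is good.
\item Every $(k+1)$-cell of $Y$ within distance $M^7/2$ of $x$ is good.
\item The cell $x$ is at distance at least $M^7/2$ from every $Z_i$.
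\end{enumerate}

By the first fact, the $M^6$-clusters of free cells, taken from both sets together, have at most $C$ members. We treat only the clusters meeting $B(0,R_k+L_{k+1})$. For each of them choose $t$ uniformly with $|t|\le M^5$, and translate $X$ by $t$ near the cluster, using Lemma \ref{l:shift}. With probability at least $1-C/M$, each free cell of the cluster ends up at distance at least $M^4$ from the free cells of the other set, and from the boundaries of the $(k+1)$-cells of the other set. Fix such choices.

Now take an $M^2$-cluster $\cA$ of the treated free cells of $X$. It has at most $2^d$ parents, all good, so it has at most $2^dn_0$ members and weight at most $2^dg_k=\log L_k$. It lies well inside a single $(k+1)$-cell of $Y$, which is good by the second fact. Thus $\cA$ is a request in a stocked cell, and Definition \ref{d:stock} provides a vector $t$ and a zone. Translate $X$ by $t$ near $\cA$, using Lemma \ref{l:shift}, and add this zone to the family. Do the same for the free cells of $Y$, with the roles exchanged.

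These last shifts have disjoint supports. By the third fact, none of the shifts made for the free cells disturbs the zones $Z_i$. All zones are served and well separated, and every bad $k$-cell meeting $B(0,R_k)$ is covered. We have composed $H$ with at most seven $k$-shifts, which gives the required Lipschitz bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:transport}]
Applying Lemma \ref{l:down} repeatedly, we reach a $0$-arrangement, with $R_0\ge L_{K+1}/2$. Compare the densities
\[
(H\circ\varphi_X)_\#\mu_X\qquad\text{and}\qquad(\varphi_Y)_\#\mu_Y .
\]
In $B(0,R_0)$ all islands lie in zones, so outside the zones both densities equal $1$.

Let $Z$ be a zone of $Y$, and let $f,G$ be the maps of the corresponding source. On the image of each island $Q$ of $X$ in $Z$, apply $G\circ\psi_Q\circ f^{-1}$, which fixes the boundary of this image. This carries the first density on $Z$ to within bounded transport distance of $\sigma|_Z$. Then apply the map $\Theta$ of Definition \ref{d:serve}. We obtain a $C_*$-bi-Lipschitz map, supported in $Z$, which carries the first density on $Z$ to within distance $C_*$ of the second. For a zone of $X$ we do the same with the roles exchanged, invert the result and conjugate it by $H$.

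The zones are disjoint, so these maps combine into one $C_*$-bi-Lipschitz map $\Theta_K$. Put $\Psi_K=\varphi_Y^{-1}\circ\Theta_K\circ H\circ\varphi_X$. Then $(\Psi_K)_\#\mu_X$ and $\mu_Y$ have restrictions, to sets containing $B(0,R_0/2)$, which are at transport distance at most $C_*$.

For $k\ge k_0$ there are no bad $k$-cells in $B(0,L_{k+2})$. By downward induction, the $k$-arrangement has no zones in $B(0,L_{k+2}/2)$, and its map is the identity there. The remaining shifts move points by at most $CL_{k_0}$ in total, and the zones created below level $k_0$ have diameter at most $L_{k_0}$. Hence $\Psi_K(0)$ is bounded as $K\to\infty$. Along a subsequence, the maps converge locally uniformly and the couplings converge vaguely. The limit $\Psi$ is $C_*$-bi-Lipschitz, and $\Psi_\#\mu_X\approx_{C_*}\mu_Y$. The points of both sets have the same mass and were spread only over unit cells. Undoing the rescaling of \S\ref{s:dyadic} proves the theorem.
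\end{proof}

\section{Proof of Theorem \ref{t:class}(ii)}\label{s:contrast}
\begin{lemma}\label{l:bk}
Let $L\ge1$ and $0<s<t$. There is a measurable set $S\subset\R^d$ such that no $L$-bi-Lipschitz map $F$ of $\R^d$ has $|JF|\ge t$ a.e.\ on $S$ and $|JF|\le s$ a.e.\ outside $S$.
\end{lemma}

\begin{proof}
Suppose that every $S$ admits such a map, and call it a solution for $S$. Let
\[
K=\sup_S\ \inf\{\|\partial_1F\|_\infty:\ F\text{ is a solution for }S\}\in[1/L,L].
\]
Fix a small $\varepsilon>0$, and choose $S_0$ for which the infimum exceeds $K-\varepsilon$. Take a dense sequence of lines parallel to $e_1$. Obtain $S_n$ from $S_0$ by covering each of the first $n$ lines with a row of cubes of side $\delta_n$, which lie alternately inside and outside $S_n$. We take $\delta_n$ so small that the rows are disjoint and $n\delta_n^{d-1}\to0$. Then $1_{S_n}\to1_{S_0}$ locally in $L^1$.

Choose solutions $F_n$ for $S_n$ with $F_n(0)=0$ and $\|\partial_1F_n\|_\infty\le K+\varepsilon$. By weak continuity of Jacobians, a subsequence converges to a solution $F$ for $S_0$. So $F$ stretches some segment of one of our lines by a factor greater than $K-\varepsilon$. Let $v$ be the unit vector in the direction of the chord joining the images of its endpoints. For large $n$, the mean of $\partial_1F_n\cdot v$ over the cubes along this segment is at least $K-2\varepsilon$. Hence the mean of $|\partial_1F_n-Kv|^2$ over these cubes is $O(\varepsilon)$, and the same bound holds on the union of some adjacent pair $Q$ and $Q+\delta_ne_1$.

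The $2L$-Lipschitz function $F_n(x+\delta_ne_1)-F_n(x)-K\delta_nv$ therefore has mean square $O(\varepsilon\delta_n^2)$ on $Q$. So it is uniformly $o(1)\delta_n$ there, as $\varepsilon\to0$. It follows that the images of the two cubes have volumes differing by $o(1)\delta_n^d$. But these volumes differ by at least $(t-s)\delta_n^d$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:class}(ii)]
We may assume that $b/a>b'/a'$, so that $Y$ is a separated net. Almost surely $X$ contains every finite pattern of occupation numbers. Suppose that there is an $L$-bi-Lipschitz bijection from $X$ onto $Y$.

If $a=0$, its inverse gives a quasi-isometric embedding of $\R^d$ into itself whose image misses arbitrarily large balls. This is impossible, as such embeddings are coarsely onto.

If $a>0$, take $S$ from Lemma \ref{l:bk} with $s=a/a'$ and $t=b/b'$. Suitable translates and rescalings of the counting measure of $X$ converge vaguely to the density $\rho=b1_S+a1_{S^c}$. Along a subsequence, the correspondingly rescaled and recentred bijections converge to an $L$-bi-Lipschitz map $F$ of $\R^d$. The measure $F_\#\rho$ is a limit of rescaled counting measures of $Y$, so its density lies in $[a',b']$. Hence $|JF|\ge b/b'$ on $S$ and $|JF|\le a/a'$ outside $S$. This contradicts the choice of $S$.
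\end{proof}

The same argument with $a'=b'=1$ shows that almost surely none of these random sets is bi-Lipschitz equivalent to $\Z^d$.

\appendix
\section{Estimates for the Divergence Equation}\label{s:app}
\begin{proof}[Proof of Lemma \ref{l:bog}]
By scaling take $Q=[0,1]^d$. Let $\zeta$ be a smooth probability density supported in $\{\ell\ge1/4\}$. Bogovskii's formula \cite{Bog} states that
\[
V(x)=\int_QF(y)\,N(x,y)\,dy,\qquad N(x,y)=(x-y)\int_1^\infty\zeta(y+s(x-y))\,s^{d-1}\,ds,
\]
satisfies $\dv V=F$. Direct differentiation gives
\[
|N|+|(\nabla_x+\nabla_y)N|\le C|x-y|^{1-d},\qquad|\nabla_xN|\le C|x-y|^{-d}.
\]
If $N(x,y)\ne0$, then $x=(1-1/s)y+z/s$ for some $s\ge1$ and some $z$ with $\ell(z)\ge1/4$. As $\ell$ is concave, $\ell(x)\ge1/(4s)\ge c|x-y|$. So only the points with $|x-y|\le C\ell(x)$ contribute, and $|V|\le C\ell$.

To estimate $DV(x)$, write $F=F_1+F_2$ using a smooth cutoff, with $F_1$ supported in $B(x,\ell(x)/2)$ and $F_2$ vanishing on $B(x,\ell(x)/4)$. The contribution of $F_2$ is at most the integral of $C|x-y|^{-d}$ over $\ell(x)/4\le|x-y|\le C\ell(x)$, which is bounded. For $F_1$, write $\nabla_x=(\nabla_x+\nabla_y)-\nabla_y$ and integrate by parts. Since $|\nabla F_1|\le C/\ell(x)$, and $|x-y|^{1-d}$ has integral at most $C\ell(x)$ over the support of $F_1$, this contribution is bounded as well.
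\end{proof}

\end{document}
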